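\documentclass[12pt]{article}

\usepackage{theorem}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{times}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \cL {\mathcal L}
\def \cE {\mathcal E}
\def \eps {\varepsilon}
\def \vphi {\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{inequality}{Inequality}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Shadows of convex bodies and the stability of the Brunn-Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the constant in the quantitative Brunn-Minkowski inequality for
convex bodies in $\RR^n$ has order $n^2$, as conjectured by Harutyunyan. The
previous bound was of order $n^5$. We also find the sharp upper bound for the
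volume of a hyperplane projection of an isotropic convex body. It has order
$\sqrt{n}$ and is attained by the simplex in odd dimensions. Both results come
from an infinitesimal log-Brunn-Minkowski inequality that requires no symmetry.
\end{abstract}

\section{Introduction}
\label{sec1}

Two convex bodies that nearly attain equality in the Brunn-Minkowski inequality
must be nearly homothetic. In a fixed dimension this principle is well
understood, but the available estimates deteriorate quickly as the dimension
grows. For convex bodies $K, L \subset \RR^n$, let $\tilde{K}, \tilde{L}$ be
their dilates of volume one, and set
$$ A(K,L) = \inf_{x \in \RR^n} Vol_n \left( \tilde{K} \triangle (\tilde{L} + x) \right), \ \ \ \ \
r(K,L) = \max \left \{ \frac{Vol_n(K)}{Vol_n(L)}, \frac{Vol_n(L)}{Vol_n(K)} \right \}^{1/n}. $$
Let $B_n$ be the least number such that all convex bodies $K, L \subset \RR^n$
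satisfy
\begin{equation}
Vol_n(K + L)^{1/n} \geq \left( Vol_n(K)^{1/n} + Vol_n(L)^{1/n} \right)
\left( 1 + \frac{A(K,L)^2}{B_n \, r(K,L)} \right). \label{eq_FMP}
\end{equation}

\begin{question} Is there a universal constant $C$ such that $B_n \leq C n^2$
for all $n$? \label{q_stab}
\end{question}

Figalli, Maggi and Pratelli \cite{FMP1, FMP2} proved that $B_n$ is finite, and
that it grows at most polynomially. Their bound was lowered to $C n^7$ by Segal
\cite{Segal} and to $C n^{5.5}$ by Kolesnikov and Milman \cite{KM}. The latter
estimate involves the Kannan-Lov\'asz-Simonovits constant, and the recent proofs
that this constant is bounded \cite{BaKa, BKL, SZ} turn it into $C n^5$.
Harutyunyan \cite{H} showed that $B_n \geq c n^2$ and conjectured that the
answer to Question \ref{q_stab} is affirmative.

\medskip The problem is a close relative of the hyperplane and thin shell
conjectures. Eldan and Klartag \cite{EK1} derived the first of these from the
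second, and ended their note by pointing to the stability of the Brunn-Minkowski
inequality. They returned to it in \cite{EK2}, where closeness is measured by
second moments and by transportation distance. Both conjectures are now theorems
of Klartag and Lehec \cite{KL1, KL2}. The symmetric difference, however, is
sensitive to the boundary of the body in a way that moments are not. A simple
instance of this difficulty is the size of a shadow. Say that $K$ is
{\it isotropic} if the uniform probability measure on $K$ has its barycenter at
the origin and its covariance matrix $Cov(K)$ is the identity.

\begin{question} Is it true that
$Vol_{n-1}(Proj_{\theta^{\perp}} K) \leq C \sqrt{n} \, Vol_n(K)$
for any isotropic convex body $K \subset \RR^n$ and any unit vector $\theta$?
\label{q_shadow}
\end{question}

We have seen this question attributed to Vempala. The largest shadow is also the
parameter that governs M\"uller's maximal inequality \cite{M}. The cube shows
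that $\sqrt{n}$ cannot be lowered. An isotropic body contains the unit ball, and
this gives the estimate with $n$ in place of $\sqrt{n}$. We know of no earlier
bound of smaller order.

\medskip In this paper we answer both questions in the affirmative.

\begin{inequality} For any convex bodies $K, L \subset \RR^n$ of volume one,
\begin{equation}
A(K,L)^2 \leq 196 \, n \, \log Vol_n \left( \frac{K+L}{2} \right). \label{eq_main}
\end{equation}
Moreover, $8 n (n-1) \leq B_n \leq 196 n^2$ for all $n \geq 1$. \label{main_thm}
\end{inequality}

Write $h_K$ for the support function of $K$ and $S_K$ for its surface area
measure on the unit sphere $S^{n-1}$. We obtain the optimal dependence on $n$
also in the anisotropic isoperimetric inequality for convex bodies, and in the
Pr\'ekopa-Leindler inequality for log-concave functions. For the latter, the
exponent $1/2$ is due to Figalli, van Hintum and Tiba \cite{FHT}, with a
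constant depending on $n$. See also B\"or\"oczky and De \cite{BD}.

\begin{corollary} \label{cor_main}
\begin{enumerate}
\item[(i)] For any convex bodies $K, L \subset \RR^n$,
$$ \int_{S^{n-1}} h_L \, dS_K \geq n Vol_n(K)^{\frac{n-1}{n}} Vol_n(L)^{\frac{1}{n}}
\left( 1 + \frac{A(K,L)^2}{98 n^2} \right). $$
\item[(ii)] Let $f, g$ be log-concave probability densities on $\RR^n$, and let
$h(z) = \sup_{x} \sqrt{f(z+x) g(z-x)}$. Then,
$$ \inf_{a \in \RR^n} \int_{\RR^n} |f(x) - g(x-a)| dx \leq 14 \sqrt{(n+1) \log \int_{\RR^n} h}. $$
\end{enumerate}
\end{corollary}

Our answer to Question \ref{q_shadow} comes with the best possible constant.

\begin{inequality} Let $K \subset \RR^n$ be an isotropic convex body and let
$\theta \in S^{n-1}$. Then,
\begin{equation}
\int_{S^{n-1}} \frac{(u \cdot \theta)^2}{h_K(u)} \, dS_K(u) \leq \frac{n}{n+2} \, Vol_n(K),
\label{eq_normals}
\end{equation}
and consequently
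\begin{equation}
Vol_{n-1}(Proj_{\theta^{\perp}} K) \leq \frac{n}{2 \sqrt{n+2}} \, Vol_n(K).
\label{eq_shadow}
\end{equation}
The simplex attains equality in (\ref{eq_normals}) for all $\theta$. When $n$ is
odd, it attains equality in (\ref{eq_shadow}) for some $\theta$.
\label{shadow_thm}
\end{inequality}

These results have a common source. The Brunn-Minkowski inequality implies that
$t \mapsto \log Vol_n(K + tL)$ is concave. We bound its second derivative in
terms of the normal velocity of the boundary, with a correction that depends
only on the velocity of the barycenter.

\begin{inequality} Let $K \subset \RR^n$ be a convex body whose barycenter lies
at the origin, and let $L \subset \RR^n$ be a non-empty, compact, convex set.
For $t \geq 0$ let $\vphi(t) = \log Vol_n(K + tL)$ and let $b(t)$ be the
barycenter of $K + tL$. Then,
$$ \frac{1}{Vol_n(K)} \int_{S^{n-1}} \frac{h_L^2}{h_K} \, dS_K \leq
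-\vphi''(0) + Cov(K)^{-1} b'(0) \cdot b'(0). $$
\label{local_thm}
\end{inequality}

When $K = -K$ and $L = -L$, the last term vanishes and Inequality
\ref{local_thm} is the infinitesimal form of the log-Brunn-Minkowski inequality.
That inequality was conjectured by B\"or\"oczky, Lutwak, Yang and Zhang
\cite{BLYZ} and recently proved by OpenAI \cite{O}. Kolesnikov and Milman
\cite{KM} had observed that such infinitesimal inequalities yield stability, so
for centrally-symmetric pairs Inequality \ref{main_thm} is essentially a
consequence of \cite{KM, O}. Inequality \ref{shadow_thm} concerns translations,
which are odd perturbations, and so it lies outside the symmetric theory even
when $K = -K$.

\medskip We use the moment map method of \cite{O}, which also underlies the work
of Chen and Klartag \cite{CK} and Letwin \cite{Let} on the thin shell. In
particular, the test functions and the sum of squares in Lemma \ref{lem_tensor}
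follow our recollection of the argument for even potentials in \cite{O}, and the
credit for that idea belongs there. We prove the lemma in full. What we add is
that symmetry may be dispensed with by working modulo affine functions, that the
price for this is exactly the barycenter term, and that the resulting inequality
settles Questions \ref{q_stab} and \ref{q_shadow}. The analytic part of the
argument is in Section \ref{sec2} and the geometric part is in Section
\ref{sec3}. The slicing, thin shell and Kannan-Lov\'asz-Simonovits theorems are
not used.

\medskip Throughout, a convex body is a compact, convex set with non-empty
interior, and smooth means $C^{\infty}$. Inequalities between symmetric matrices
are in the sense of quadratic forms. The total variation distance between two
probability densities is $d_{TV}(f,g) = \frac{1}{2} \int |f-g|$. We refer to
Schneider \cite{S} for the standard facts on convex bodies.

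\section{A Riemannian metric associated with a log-concave measure}
\label{sec2}

In this section $\mu$ is a probability measure on $\RR^n$ with barycenter at the
origin and density $e^{-V}$, where $V$ is smooth and
$\nabla^2 V \geq \alpha Id$ for some $\alpha > 0$. We rely on the following known
fact. There is a smooth convex function $\Phi: \RR^n \rightarrow \RR$ such that
$\nabla \Phi$ is a diffeomorphism of $\RR^n$ that pushes the measure
$e^{-\Phi(y)} dy$ forward to $\mu$, and
\begin{equation}
0 < \nabla^2 \Phi \leq \alpha^{-1} Id. \label{eq_bound}
\end{equation}
The existence of $\Phi$ is due to Cordero-Erausquin and Klartag \cite{CEK}. For
the upper bound in (\ref{eq_bound}) see Fathi \cite[Corollary 2.4]{F}, which
builds on Klartag \cite{K}. The regularity follows from the theory of monotone
maps between positive densities on $\RR^n$, see Cordero-Erausquin and Figalli
\cite{CEF}.

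\medskip Define a field of positive-definite matrices by
$\tau(\nabla \Phi(y)) = \nabla^2 \Phi(y)$. Our Riemannian metric on $\RR^n$ is
$\tau^{-1}$. It is complete, by (\ref{eq_bound}).

\medskip In this section repeated indices are summed, and subscripts on scalar
functions denote partial derivatives. The formal adjoint of $\partial_j$ in
$L^2(\mu)$ is $\partial_j^* = V_j - \partial_j$, and
\begin{equation}
\partial_i \partial_j^* = \partial_j^* \partial_i + V_{ij}, \ \ \ \ \ \ \ \
\partial_j^*(fg) = f \partial_j^* g - g \partial_j f. \label{eq_rules}
\end{equation}
For a compactly-supported, smooth $f$, an integration by parts gives
$\int \Phi_i f(\nabla \Phi) e^{-\Phi} = \int \Phi_{ij} f_j(\nabla \Phi) e^{-\Phi}$.
In other words,
\begin{equation}
\partial_j^* \tau_{ij} = x_i. \label{eq_stein}
\end{equation}
By the chain rule, the tensor
$$ C_{ijk} = \tau_{il} \partial_l \tau_{jk} $$
consists of the third derivatives of $\Phi$, so it is symmetric in all three
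indices. Apply $\partial_k$ to (\ref{eq_stein}), multiply by $\tau_{lk}$ and use
(\ref{eq_rules}). This yields the identity, familiar from \cite{K},
\begin{equation}
(\tau \nabla^2 V \tau)_{il} + \partial_j \tau_{lk} \, \partial_k \tau_{ij} + \partial_j^* C_{ilj} = \tau_{il}.
\label{eq_MA}
\end{equation}
The non-negative weighted Laplacian of $(\RR^n, \tau^{-1}, \mu)$ is
$$ \cL u = \partial_j^* (\tau_{jk} u_k) = x \cdot \nabla u - Tr(\tau \nabla^2 u). $$

\begin{lemma} Let $u: \RR^n \rightarrow \RR$ be smooth and compactly-supported.
Denote
$$ U = \nabla^2 u, \ \ \ \ \ M = \tau U \tau, \ \ \ \ \ w_i = \partial_j^* M_{ij},
\ \ \ \ \ \psi = \partial_i^* w_i. $$
Then $\psi = (\cL^2 - \cL) u$, and
\begin{equation}
\int \psi^2 d \mu \geq \int \nabla^2 V w \cdot w \, d\mu
+ \int Tr \left( U \tau \nabla^2 V \tau U \tau \right) d \mu.
\label{eq_tensor}
\end{equation}
\label{lem_tensor}
\end{lemma}

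\emph{Proof:} Set $q = \cL u - u$. From (\ref{eq_rules}), (\ref{eq_stein}) and
the symmetry of $C$,
\begin{align*}
w_i = \partial_j^* (\tau_{jm} u_{mk} \tau_{ki})
& = x_m u_{mk} \tau_{ki} - \tau_{jm} u_{jmk} \tau_{ki} - u_{mk} C_{mki} \\
& = \tau_{il} \left( x_m u_{ml} - \tau_{jm} u_{jml} - u_{mk} \partial_l \tau_{mk} \right)
= \tau_{il} q_l.
\end{align*}
Hence $\psi = \cL q = (\cL^2 - \cL) u$. It also follows that the matrix
$$ W_{ij} := \tau_{il} \partial_l w_j = C_{ijk} q_k + \tau_{il} \tau_{jk} q_{kl} $$
is symmetric. All of the integrands below are compactly-supported, so we may
integrate by parts freely. By (\ref{eq_rules}),
$$ \int \psi^2 d\mu = \int w_i \, \partial_i \partial_j^* w_j \, d \mu
= \int \nabla^2 V w \cdot w \, d\mu + \int \partial_i w_j \, \partial_j w_i \, d \mu. $$
Write $\cE$ for the last integral in (\ref{eq_tensor}). It remains to prove that
\begin{equation}
\cE \leq \int \partial_i w_j \, \partial_j w_i \, d \mu. \label{eq_goal}
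\end{equation}
We express $\cE$ in two ways. First, by (\ref{eq_rules}),
$$ \int U_{ij} W_{ij} d\mu = \int (U \tau)_{jl} \, \partial_l \partial_k^* M_{jk} \, d\mu
= \cE + \int \partial_k (U \tau)_{jl} \, \partial_l M_{jk} \, d\mu. $$
Second, integrating (\ref{eq_MA}) against $N = U \tau U$ we get
$$ \int Tr(\tau U \tau U) d\mu = \cE + \int \left[
\partial_j \tau_{lk} \, \partial_k \tau_{ij} \, N_{il} + C_{ilj} \partial_j N_{il} \right] d\mu. $$
Subtract the second identity from twice the first:
\begin{equation}
\int \left[ 2 U_{ij} W_{ij} - Tr(\tau U \tau U) \right] d \mu = \cE + \int \Gamma d \mu,
\label{eq_two}
\end{equation}
where
$$ \Gamma = 2 \partial_k (U \tau)_{jl} \, \partial_l M_{jk}
- \partial_j \tau_{lk} \, \partial_k \tau_{ij} \, N_{il} - C_{ilj} \partial_j N_{il}. $$
Thus (\ref{eq_goal}) follows from the two pointwise inequalities
\begin{equation}
2 U_{ij} W_{ij} - Tr(\tau U \tau U) \leq \partial_i w_j \, \partial_j w_i,
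\ \ \ \ \ \ \ \ \ \ \Gamma \geq 0. \label{eq_pointwise}
\end{equation}
Under a linear change of coordinates, the indices of $\tau, C, M, W, w$ are
contravariant and the indices of derivatives are covariant. Each term in
(\ref{eq_pointwise}) is a complete contraction, and is therefore invariant. So we
may assume that $\tau = Id$ at the point under consideration. At that point
$\partial_i w_j = W_{ij} = W_{ji}$, and the first inequality in
(\ref{eq_pointwise}) says that $\sum_{i,j} (U_{ij} - W_{ij})^2 \geq 0$.

\medskip For the second, note that $\partial_i \tau_{jk} = C_{ijk}$ at our point,
and put
$$ S_{ijk} = u_{ijk}, \ \ \ \ \ \ R_{ijk} = C_{ijm} u_{mk}, \ \ \ \ \ \ R'_{ijk} = R_{ikj}. $$
The tensor $S$ is symmetric, and $R$ is symmetric in its first two indices. We
have
$$ \partial_k (U \tau)_{jl} = S_{jkl} + R_{klj}, \ \ \ \ \ \ \
\partial_l M_{jk} = S_{jkl} + R_{ljk} + R_{lkj}, $$
and $\partial_j N_{il} = S_{ijm} u_{ml} + u_{im} S_{jlm} + u_{im} C_{jmk} u_{kl}$.
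With the standard scalar product of $3$-tensors,
\begin{align*}
\partial_k (U \tau)_{jl} \, \partial_l M_{jk} & = |S|^2 + 3 \langle S, R \rangle + |R|^2 + \langle R, R' \rangle, \\
\partial_j \tau_{lk} \, \partial_k \tau_{ij} \, N_{il} & = |R|^2, \\
C_{ilj} \partial_j N_{il} & = 2 \langle S, R \rangle + \langle R, R' \rangle.
\end{align*}
Since $|R'| = |R|$ and $\langle S, R' \rangle = \langle S, R \rangle$, we
conclude that
$$ \Gamma = 2 |S|^2 + 4 \langle S, R \rangle + |R|^2 + \langle R, R' \rangle
= \frac{1}{2} \left| 2 S + R + R' \right|^2 \geq 0. $$
\hfill $\square$

\medskip The functions $\psi$ from Lemma \ref{lem_tensor} are orthogonal to all
affine functions. There is no other constraint on them.

\begin{lemma} Suppose that $F \in L^2(\mu)$ is orthogonal to $(\cL^2 - \cL) u$
for all smooth, compactly-supported $u$. Then $F$ is affine. \label{lem_dense}
\end{lemma}

\emph{Proof:} By Chernoff's theorem \cite{Ch}, on a complete Riemannian manifold
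with a smooth, positive measure, every power of the weighted Laplacian is
essentially self-adjoint on the smooth, compactly-supported functions. Denote
the self-adjoint closure of $\cL$ by the same letter. These functions form a
core for $\cL^2$, and hence for the self-adjoint operator $\cL^2 - \cL$, which
has the same domain and an equivalent graph norm. Therefore $F$ lies in the
kernel of $\cL^2 - \cL$, and there are smooth, compactly-supported functions
$u^{(k)}$ with $u^{(k)} \rightarrow F$ and $(\cL^2 - \cL) u^{(k)} \rightarrow 0$
in $L^2(\mu)$. By Lemma \ref{lem_tensor} and two integrations by parts,
$$ \int Tr \left( \tau \nabla^2 u^{(k)} \tau \nabla^2 u^{(k)} \right) d \mu
= \int u^{(k)} (\cL^2 - \cL) u^{(k)} d \mu \longrightarrow 0. $$
Since $\tau$ is continuous and positive-definite, $\nabla^2 u^{(k)}$ tends to
zero in $L^2_{loc}$. Thus $\nabla^2 F = 0$ in the sense of distributions.
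\hfill $\square$

\medskip For $F \in L^2(\mu)$ write $D_{\mu}(F)$ for the square of the distance
in $L^2(\mu)$ from $F$ to the space of affine functions. If $X$ is a random
vector with law $\mu$, then
\begin{equation}
D_{\mu}(F) = Var(F(X)) - Cov(\mu)^{-1} z \cdot z, \ \ \ \ \ \ \ \ z = \EE F(X) (X - \EE X).
\label{eq_D}
\end{equation}
When $G = 0$, the next proposition follows from the Brascamp-Lieb inequality
\cite{BL}. Its point is that a part of the function may be paid for with second
derivatives, at no cost in the constant.

\begin{proposition} Let $g, G: \RR^n \rightarrow \RR$ be smooth functions with
$g + G \in L^2(\mu)$. Then,
$$ D_{\mu}(g + G) \leq \int (\nabla^2 V)^{-1} \nabla g \cdot \nabla g \, d\mu
+ \int Tr \left( \tau \nabla^2 G (\nabla^2 V)^{-1} \nabla^2 G \right) d\mu. $$
\label{prop_BL}
\end{proposition}

\emph{Proof:} Let $u, U, w, \psi$ be as in Lemma \ref{lem_tensor}, and abbreviate
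$H = \nabla^2 V$. Then
$$ \int (g + G) \psi d\mu = \int \left[ \nabla g \cdot w + Tr(\nabla^2 G \tau U \tau) \right] d\mu. $$
We have $2 \nabla g \cdot w \leq H^{-1} \nabla g \cdot \nabla g + H w \cdot w$.
The second summand is the Hilbert-Schmidt scalar product of
$H^{-1/2} \nabla^2 G \tau^{1/2}$ and $H^{1/2} \tau U \tau^{1/2}$, so
$$ 2 Tr(\nabla^2 G \tau U \tau) \leq Tr \left( \tau \nabla^2 G H^{-1} \nabla^2 G \right)
+ Tr(U \tau H \tau U \tau). $$
In view of (\ref{eq_tensor}), the quantity
$2 \int (g + G) \psi d\mu - \int \psi^2 d \mu$ is at most the right-hand side in
the proposition. By Lemma \ref{lem_dense} the functions $\psi$ form a dense
subspace of the orthogonal complement to the affine functions. The supremum of
this quantity over all $\psi$ is therefore $D_{\mu}(g + G)$. \hfill $\square$

\section{Inequalities}
\label{sec3}

We apply Proposition \ref{prop_BL} to sums of exponentials, which will serve as
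smooth substitutes for the facets of a polytope. The matrix $\tau$ does not
appear in the resulting estimate. From now on all sums are written explicitly,
and $\ell$ is a linear functional on $\RR^n$, possibly zero.

\begin{lemma} Let $f_i(x) = \exp(y_i \cdot x - s_i)$ for $i = 1,\ldots,N$, where
$s_i \in \RR$ and the origin lies in the interior of the convex hull of
$y_1,\ldots,y_N$. Let $X$ be a random vector whose law $\mu$ has density
proportional to $\exp(-\ell - \sum_i f_i)$. Denote
$$ e_i = \EE f_i(X), \ \ \ \ \ \ \ \ m_i = \EE f_i(X) \, y_i \cdot (X - \EE X). $$
Then for any $c_1,\ldots,c_N \in \RR$,
\begin{equation}
D_{\mu} \left( \sum_i c_i f_i \right) \leq \sum_i c_i^2 e_i - \sum_i \frac{c_i^2 e_i^2}{e_i + m_i}.
\label{eq_soft}
\end{equation}
\label{lem_soft}
\end{lemma}

\emph{Proof:} Note that $e_i > 0$, and that $m_i \geq 0$ since $f_i$ is an
increasing function of $y_i \cdot x$. Add $\alpha |x|^2 / 2$ to the potential. By
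dominated convergence, both sides of (\ref{eq_soft}) are continuous as
$\alpha \rightarrow 0^+$, so it suffices to treat $\alpha > 0$. After a
translation we are in the setting of Section \ref{sec2}, and
$\nabla^2 V \geq \sum_i f_i \, y_i \otimes y_i$. The Cauchy-Schwarz inequality
then shows that for any numbers $a_i$,
\begin{equation}
(\nabla^2 V)^{-1} \Big( \sum_i a_i f_i y_i \Big) \cdot \Big( \sum_i a_i f_i y_i \Big) \leq \sum_i a_i^2 f_i.
\label{eq_CS}
\end{equation}
Take $g = \sum_i a_i f_i$ and $G = \sum_i b_i f_i$ with $a_i + b_i = c_i$. For
$\theta \in \RR^n$ we have
$\nabla^2 G \, \theta = \sum_i b_i (y_i \cdot \theta) f_i y_i$, so (\ref{eq_CS})
gives
$$ \nabla^2 G (\nabla^2 V)^{-1} \nabla^2 G \leq \sum_i b_i^2 f_i \, y_i \otimes y_i. $$
By (\ref{eq_stein}), $\int f_i \, \tau y_i \cdot y_i \, d\mu = m_i$. This
integration by parts is legitimate, as $\tau$ is bounded and $\mu$ has gaussian
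decay. Proposition \ref{prop_BL} thus bounds the left-hand side of
(\ref{eq_soft}) by $\sum_i (a_i^2 e_i + b_i^2 m_i)$. The choice
$a_i = c_i m_i / (e_i + m_i)$ yields (\ref{eq_soft}). \hfill $\square$

\medskip Let $\nu$ be the measure on $\RR^n$ with density $e^{-\ell}$. For a
convex body $K$ write $\nu_K$ for the restriction of $\nu$ to $K$, normalized to
be a probability measure. A translation multiplies $\nu$ by a constant, hence
$\nu_{K + a}$ is the translate of $\nu_K$ by $a$.

\medskip By a {\it linear family} we mean $n$-dimensional polytopes
$$ P_t = \{ x \in \RR^n ; x \cdot u_i \leq h_i + t v_i \ \text{for} \ i=1,\ldots,N \}, $$
where $t$ ranges over an open interval, such that all of the $P_t$ have the same
normal fan, and $u_1,\ldots,u_N$ are the distinct outer unit normals to their
facets $F_1(t),\ldots,F_N(t)$. When $K$ and $L$ are polytopes and $K$ has
non-empty interior, examples are $K + tL$ for $t > 0$ and $(1-t)K + tL$ for
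$0 < t < 1$. Let $b(t)$ and $\Sigma(t)$ be the barycenter and the covariance
matrix of $\nu_{P_t}$, and set
$$ \vphi(t) = \log \nu(P_t), \ \ \ \ \ p_i(t) = \frac{1}{\nu(P_t)} \int_{F_i(t)} e^{-\ell},
\ \ \ \ \ k_i(t) = h_i + t v_i - u_i \cdot b(t). $$
These are smooth functions of $t$, because the vertices of $P_t$ depend affinely
on $t$. The numbers $p_i$ and $k_i$ are positive. The divergence theorem, applied
to $(x - b) e^{-\ell}$, gives
\begin{equation}
\sum_i p_i k_i = n. \label{eq_div}
\end{equation}

\begin{lemma} For any linear family, and at any time $t$,
\begin{equation}
\sum_i \frac{p_i v_i^2}{k_i} \leq -\vphi'' + \Sigma^{-1} b' \cdot b'. \label{eq_hard}
\end{equation}
Furthermore,
\begin{equation}
\sum_i p_i |k_i'| \leq \sqrt{-n \vphi''}. \label{eq_speed}
\end{equation}
\label{lem_hard}
\end{lemma}

\emph{Proof:} For $\lambda \geq 1$ put
$$ f_i(x) = e^{\lambda (x \cdot u_i - h_i - t v_i)}, \ \ \ \ \ V = \ell + \sum_i f_i,
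\ \ \ \ \ \vphi_{\lambda}(t) = \log \int_{\RR^n} e^{-V}. $$
Let $\mu$ be the probability measure with density proportional to $e^{-V}$, and
use the notation of Lemma \ref{lem_soft} with $c_i = \lambda v_i$ and
$F = \sum_i c_i f_i$. Differentiating twice in $t$, we find that
$\vphi_{\lambda}'' = Var(F(X)) - \sum_i c_i^2 e_i$. Therefore, by (\ref{eq_D})
and (\ref{eq_soft}),
\begin{equation}
\vphi_{\lambda}'' \leq - \sum_i \frac{v_i^2 (\lambda e_i)^2}{e_i + m_i} + Cov(\mu)^{-1} z \cdot z,
\ \ \ \ \ \ z = \sum_i v_i \, \EE \lambda f_i(X) (X - \EE X).
\label{eq_lambda}
\end{equation}
We claim that for any polynomial $\chi$, as $\lambda \rightarrow \infty$,
\begin{equation}
\int_{\RR^n} \chi e^{-V} \rightarrow \int_{P_t} \chi e^{-\ell}, \ \ \ \ \ \ \ \
\int_{\RR^n} \chi \lambda f_i e^{-V} \rightarrow \int_{F_i(t)} \chi e^{-\ell}.
\label{eq_limits}
\end{equation}
Indeed, $\ell + \frac{1}{2} \sum_j f_j \geq |x| - C_0$, where $C_0$ depends
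neither on $\lambda \geq 1$ nor on $t$ in a given compact interval. The first
limit follows by dominated convergence. For the second, write
$x = x' + (h_i + t v_i + s / \lambda) u_i$ with $x' \perp u_i$. Then
$\lambda f_i dx = e^s ds dx'$, and the integrand is dominated by a multiple of
$\exp(s - e^s / 2 - |x'| / 2)$. For almost every $x'$, the factor
$\exp(-\sum_{j \neq i} f_j)$ tends to one or to zero, according to whether
$x' + (h_i + t v_i) u_i$ belongs to $F_i(t)$ or not. Since
$\int_{\RR} \exp(s - e^s) ds = 1$, the claim follows. The same argument applies
when $t$ varies with $\lambda$ and converges, so the limits are locally uniform
in $t$.

\medskip From (\ref{eq_limits}) we see that, locally uniformly in $t$,
$$ \vphi_{\lambda} \rightarrow \vphi, \ \ \ \ \lambda e_i \rightarrow p_i, \ \ \ \ e_i \rightarrow 0,
\ \ \ \ m_i \rightarrow p_i k_i, \ \ \ \ Cov(\mu) \rightarrow \Sigma, $$
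and
$$ z \rightarrow \frac{1}{\nu(P_t)} \sum_i v_i \int_{F_i(t)} (x - b) e^{-\ell} = b'. $$
Passing to the limit in (\ref{eq_lambda}) we obtain (\ref{eq_hard}) in the sense
of distributions. Both sides are continuous, so it holds at every $t$.

\medskip Next, fix $t_0$ and apply (\ref{eq_hard}) at $t_0$ to the linear family
$P_t - (t - t_0) b'(t_0)$. This modification adds an affine function to $\vphi$,
replaces $v_i$ by $v_i - u_i \cdot b'(t_0) = k_i'(t_0)$, and makes the derivative
of the barycenter vanish at $t_0$. Hence
$\sum_i p_i (k_i')^2 / k_i \leq -\vphi''$. Now (\ref{eq_speed}) follows from
(\ref{eq_div}) and the Cauchy-Schwarz inequality. \hfill $\square$

\medskip \emph{Proof of Inequality \ref{local_thm}:} Take $\ell = 0$. When $K$
and $L$ are polytopes and $t > 0$, inequality (\ref{eq_hard}) for $P_t = K + tL$
reads
$$ \frac{1}{Vol_n(P_t)} \int_{S^{n-1}} \frac{h_L^2}{h_{P_t - b(t)}} dS_{P_t}
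\leq -\vphi''(t) + Cov(P_t)^{-1} b'(t) \cdot b'(t). $$
For general $K$ and $L$, the functions $Vol_n(K + tL)$ and $\int_{K + tL} x dx$
are polynomials in $t \geq 0$ of degree at most $n+1$ (see \cite[Chapter 5]{S}),
so their derivatives depend continuously on $K$ and $L$. Surface area measures
are weakly continuous. We may therefore approximate $K$ and $L$ by polytopes,
and then let $t \rightarrow 0^+$. \hfill $\square$

\medskip Taking $L = \{ \theta \}$ in Inequality \ref{local_thm} gives
(\ref{eq_normals}) without the factor $n / (n+2)$. This already answers Question
\ref{q_shadow}. To reach the sharp constant we pass to the cone over $K$.

\medskip \emph{Proof of Inequality \ref{shadow_thm}:} By approximation, it is
enough to prove (\ref{eq_normals}) for an isotropic polytope $K$. Let $F_i$ be
its facets and $u_i$ their outer unit normals, and set $h_i = h_K(u_i)$ and
$p_i = Vol_{n-1}(F_i) / Vol_n(K)$. For $T > 0$ consider the polytope
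$$ P = \{ (x,s) \in \RR^n \times \RR ; \ 0 \leq s \leq T, \ x \in sK \} $$
with the weight $e^{-s}$, and write $I_j = \int_0^T s^j e^{-s} ds$. The
barycenter of $\nu_P$ is $(0, I_{n+1} / I_n)$. Its covariance matrix is
block-diagonal, and the $x$-block is $(I_{n+2} / I_n) Id$.

\medskip Apply (\ref{eq_hard}) in $\RR^{n+1}$ to the family $P + t (\theta, 0)$,
for which $\vphi$ is constant and $b' = (\theta, 0)$. The top facet has zero
normal velocity. The facet over $F_i$ has the unit normal $(u_i, -h_i) / N_i$,
where $N_i = (1 + h_i^2)^{1/2}$. Its normalized weighted area, its normal
velocity and its distance from the barycenter are, respectively,
$$ N_i p_i \frac{I_{n-1}}{I_n}, \ \ \ \ \ \ \ \ \frac{u_i \cdot \theta}{N_i},
\ \ \ \ \ \ \ \ \frac{h_i}{N_i} \cdot \frac{I_{n+1}}{I_n}. $$
Thus (\ref{eq_hard}) becomes
$$ \frac{I_{n-1}}{I_{n+1}} \sum_i \frac{p_i (u_i \cdot \theta)^2}{h_i} \leq \frac{I_n}{I_{n+2}}. $$
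As $T \rightarrow \infty$ we have $I_j \rightarrow j!$, and (\ref{eq_normals})
follows. For (\ref{eq_shadow}), combine Cauchy's projection formula with the
Cauchy-Schwarz inequality and the identity $\int h_K dS_K = n Vol_n(K)$:
\begin{equation}
2 Vol_{n-1}(Proj_{\theta^{\perp}} K) = \int_{S^{n-1}} |u \cdot \theta| dS_K(u)
\leq \sqrt{n \cdot \frac{n}{n+2}} \, Vol_n(K). \label{eq_cauchy}
\end{equation}
The isotropic simplex is regular, with inradius $h = \sqrt{(n+2)/n}$. By
symmetry the left-hand side of (\ref{eq_normals}) does not depend on $\theta$,
so it equals $S_K(S^{n-1}) / (nh) = Vol_n(K) / h^2$. This is equality in
(\ref{eq_normals}). When $n + 1$ is even, there is a direction $\theta$ whose
scalar products with the $n+1$ facet normals have the same absolute value, half
of them being positive. For this $\theta$ there is equality in
(\ref{eq_cauchy}). \hfill $\square$

\medskip We turn to stability. For convex bodies $K, L \subset \RR^n$ define
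$$ d(K,L) = \inf_{a \in \RR^n} d_{TV}(\nu_K, \nu_{L + a}), \ \ \ \ \ \ \ \
\delta(K,L) = \log \frac{\nu((K+L)/2)}{\sqrt{\nu(K) \nu(L)}}. $$
Neither quantity changes when one of the bodies is translated, and both are
continuous in the Hausdorff metric. The function $d$ is symmetric and satisfies
the triangle inequality. By the Pr\'ekopa-Leindler inequality, $\delta \geq 0$.
The estimate (\ref{eq_speed}) will control the middle part of the segment from
$K$ to $L$, and the next lemma takes care of its ends.

\begin{lemma} For any convex bodies $K, L \subset \RR^n$,
$$ d \left( K, \frac{K+L}{2} \right) \leq \delta(K,L) + 1 - \sqrt{1 - d(K,L)}. $$
\label{lem_ends}
\end{lemma}

\emph{Proof:} Write $Z = (K+L)/2$ and $\delta = \delta(K,L)$. We have
$$ 1 - d_{TV}(\nu_K, \nu_L) = \frac{\nu(K \cap L)}{\max \{ \nu(K), \nu(L) \}}. $$
The set $K \cap Z$ contains $(K + (K \cap L))/2$, so
$\nu(K \cap Z) \geq \sqrt{\nu(K) \nu(K \cap L)}$ by the Pr\'ekopa-Leindler
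inequality. Also
$\max \{ \nu(K), \nu(Z) \} \leq e^{\delta} \sqrt{\nu(K) \max \{ \nu(K), \nu(L) \}}$.
Dividing, we get
$$ 1 - d_{TV}(\nu_K, \nu_Z) \geq e^{-\delta} \sqrt{1 - d_{TV}(\nu_K, \nu_L)}
\geq \sqrt{1 - d_{TV}(\nu_K, \nu_L)} - \delta. $$
It remains to optimize over the translates of $L$. \hfill $\square$

\begin{proposition} For any convex bodies $K, L \subset \RR^n$,
$$ d(K,L) \leq 7 \sqrt{n \delta(K,L)}. $$
\label{prop_stab}
\end{proposition}

\emph{Proof:} By continuity we may assume that $K$ and $L$ are polytopes. Since
$d \leq 1$, we may also assume that $\delta := \delta(K,L)$ satisfies
$n \delta \leq 1/49$. Consider $P_t = (1-t) K + t L$. The function $\vphi$ is
concave and continuous on $[0,1]$ and smooth in $(0,1)$, so
\begin{equation}
\delta = \frac{1}{2} \int_0^1 (-\vphi''(t)) \min \{ t, 1-t \} dt. \label{eq_green}
\end{equation}
The centered polytope $Q_t = P_t - b(t)$ is given by the inequalities
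$x \cdot u_i \leq k_i(t)$. Hence, for $0 < t < 1$ and $s \rightarrow t$,
$$ d_{TV}(\nu_{Q_s}, \nu_{Q_t}) \leq \frac{\nu(Q_s \triangle Q_t)}{\nu(Q_t)}
\leq |s - t| \sum_i p_i(t) |k_i'(t)| + o(|s-t|). $$
Denote $a(r) = d(P_r, P_{1/2})$. For $1/4 \leq r \leq 1/2$, we deduce from
(\ref{eq_speed}), (\ref{eq_green}) and the Cauchy-Schwarz inequality that
\begin{equation}
a(r) \leq \int_{1/4}^{1/2} \sqrt{-n \vphi''(t)} dt
\leq \sqrt{2 n \delta \int_{1/4}^{1/2} \frac{dt}{t}} \leq 1.2 \sqrt{n \delta}.
\label{eq_middle}
\end{equation}
Now let $0 \leq r \leq 1/2$. Then $(P_r + P_{1/2})/2 = P_{r'}$ with
$r' = r/2 + 1/4 \in [1/4, 1/2]$. Subtract from $\vphi$ the affine function that
agrees with it at $0$ and $1$. The resulting concave function is non-negative,
and it equals $\delta$ at $1/2$. Its value at $r'$ is thus at most
$2 (1 - r') \delta \leq 3 \delta / 2$, and consequently
$\delta(P_r, P_{1/2}) \leq \delta \leq \sqrt{n \delta} / 7$. By the triangle
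inequality, Lemma \ref{lem_ends} and (\ref{eq_middle}),
$$ a(r) \leq d(P_r, P_{r'}) + a(r') \leq 1 - \sqrt{1 - a(r)} + 1.35 \sqrt{n \delta}. $$
For $0 \leq a \leq 1/2$ we have $a - 1 + \sqrt{1-a} \geq (\sqrt{2} - 1) a$.
Therefore,
$$ a(r) \leq \frac{1}{2} \ \ \ \ \Longrightarrow \ \ \ \ a(r) \leq 3.3 \sqrt{n \delta} < \frac{1}{2}. $$
The function $a$ is continuous on $[0,1/2]$ and vanishes at $1/2$, so it never
attains the value $1/2$. We conclude that
$d(K, P_{1/2}) = a(0) \leq 3.3 \sqrt{n \delta}$. The same bound holds for $L$,
and the proposition follows from the triangle inequality. \hfill $\square$

\medskip \emph{Proof of Inequality \ref{main_thm}:} Take $\ell = 0$. For bodies
of volume one we have $A = 2d$, so (\ref{eq_main}) is Proposition
\ref{prop_stab}. For arbitrary $K$ and $L$, set
$\vphi(t) = \log Vol_n((1-t) \tilde{K} + t \tilde{L})$. This function is concave,
it vanishes at $0$ and $1$, and $\vphi(1/2) \geq A(K,L)^2 / (196 n)$. Let
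$t = Vol_n(L)^{1/n} / (Vol_n(K)^{1/n} + Vol_n(L)^{1/n})$. Then
$2 \min \{ t, 1-t \} \geq 1 / r(K,L)$, and by concavity
$$ \frac{Vol_n(K+L)^{1/n}}{Vol_n(K)^{1/n} + Vol_n(L)^{1/n}} = e^{\vphi(t)/n}
\geq 1 + \frac{\vphi(1/2)}{n \, r(K,L)} \geq 1 + \frac{A(K,L)^2}{196 n^2 r(K,L)}. $$
Thus $B_n \leq 196 n^2$.

\medskip For the lower bound we use boxes, as in \cite{H}. Let $n \geq 2$ and
$m = \lfloor n/2 \rfloor$. Let $K$ be the unit cube, and let $L$ be an
axis-parallel box with $m$ sides of length $e^{\eps}$, with $m$ sides of length
$e^{-\eps}$, and with one more side of length one if $n$ is odd. Then
$$ A(K,L) = 2 (1 - e^{-m \eps}), \ \ \ \ \ \ \ \ Vol_n((K+L)/2) = \cosh(\eps/2)^{2m}. $$
Letting $\eps \rightarrow 0^+$ in (\ref{eq_FMP}) we obtain
$B_n \geq 16 m n \geq 8 n (n-1)$. \hfill $\square$

\medskip \emph{Proof of Corollary \ref{cor_main}:} In (i) we may assume that $K$
and $L$ have volume one. With $\vphi$ as in the previous proof,
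$$ \int_{S^{n-1}} h_L dS_K - n = \vphi'(0) \geq 2 \vphi(1/2) \geq \frac{A(K,L)^2}{98 n}. $$
In (ii) we may assume that $f$ and $g$ are upper semi-continuous, since passing
to the upper semi-continuous versions changes $f, g$ and $h$ only on sets of
measure zero. Work in $\RR^n \times \RR$ with the weight $e^{-s}$. For large $T$
the sets
$$ K_T = \{ (x,s) ; e^{-T} \leq e^{-s} \leq f(x) \}, \ \ \ \ \ \
L_T = \{ (x,s) ; e^{-T} \leq e^{-s} \leq g(x) \} $$
are convex bodies, and $\nu(K_T), \nu(L_T) \rightarrow 1$ as
$T \rightarrow \infty$. The $x$-marginals of $\nu_{K_T}$ and $\nu_{L_T}$ converge
in $L^1$ to $f$ and $g$. Since $(K_T + L_T)/2$ is contained in
$\{ (x,s) ; e^{-s} \leq h(x) \}$, we have
$\limsup_T \delta(K_T, L_T) \leq \log \int h$. A translation of $L_T$ translates
its $x$-marginal, and passing to marginals does not increase the total variation
distance. Hence (ii) follows from Proposition \ref{prop_stab} in dimension
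$n+1$. \hfill $\square$

\medskip \emph{Remark.} The boxes above, and their indicator functions, show that
the dependence on $n$ in both parts of Corollary \ref{cor_main} is optimal as
well. Our argument needs both sets to be convex. The theorem of \cite{FMP2}
allows $K$ in part (i) to be any set of finite perimeter, and we do not know
whether $n^2$ remains the correct order in that generality. Nor do we obtain a
global log-Brunn-Minkowski inequality for non-symmetric bodies. The obstacle is
that the barycenter moves along a logarithmic combination, whereas Inequality
\ref{local_thm} requires it to be at the origin.

\end{document}
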